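\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\numberwithin{equation}{section}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\title[Logarithmic Sobolev inequalities on flat tori]{A sharp logarithmic Sobolev inequality on flat tori and the optimal order in the reverse Minkowski theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
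We determine the logarithmic Sobolev constant of every flat torus, in every dimension, within the factor $e$. Let $\Lambda$ be the lattice of frequencies of the torus, and let $\delta$ be the least value of $(\det M)^{1/\rk M}$ over its sublattices. We prove that the constant lies between $\pi e\delta^2$ and $\pi e^2\delta^2$. The lower bound follows from the inequality $\Ent(u^2)\le\frac n2\log\big(1+\frac{2}{\pi en\delta^2}\|\nabla u\|_2^2\big)$ for $\|u\|_2=1$, whose constant is sharp for every stable lattice. As a first application, we obtain the reverse Minkowski theorem of Regev and Stephens-Davidowitz with the optimal dependence on the dimension, and with a constant within the factor $2\pi/e$ of the best one. Next, we bound the covering radius of a stable lattice by $0.659\sqrt n$. This gives the bound $0.659^n$ in Minkowski's conjecture on products of inhomogeneous linear forms, which is exponentially smaller than Chebotarev's bound $2^{-n/2}$. Finally, we give two-sided estimates for the logarithmic Sobolev constants of finite abelian Cayley graphs, uniformly in the number of generators. The main step is to maximize over the function and the lattice together, and to show that the heat flow would improve any nonconstant maximizer.
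\end{abstract}
\maketitle

\section{Introduction}

Let $\Lambda\subset\R^n$ be a lattice of rank $n\ge1$, with dual lattice $\Lambda^*$. We consider the flat torus $\T_\Lambda=\R^n/\Lambda^*$, whose characters are $e^{2\pi i y\cdot x}$, $y\in\Lambda$. The average $\langle\,\cdot\,\rangle$ and the norms $\|\cdot\|_q$ refer to its Haar probability measure. The energy, the entropy and the logarithmic Sobolev constant are
\[
\cE(u)=\langle|\nabla u|^2\rangle,\qquad
\Ent(g)=\langle g\log g\rangle-\langle g\rangle\log\langle g\rangle,\qquad
\alpha(\Lambda)=\inf_{\Ent(u^2)>0}\frac{\cE(u)}{\Ent(u^2)}.
\]
This constant governs the hypercontractivity of the heat semigroup \cite{Gro75}. It is at most half of the spectral gap $4\pi^2\min_{y\in\Lambda\setminus\{0\}}|y|^2$. On the circle the two quantities agree.

\begin{theorema}[Rothaus \cite{Rot80}, Weissler \cite{Wei80}]\label{TA}
We have $\alpha(\Z)=2\pi^2$. By tensorization, $\alpha(\Z^n)=2\pi^2$ for all $n$.
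\end{theorema}

Frank and Ivanisvili \cite{FI26} recently obtained the analogous identity for all cycles with at least four vertices. Chen, Lam and Lu \cite{CLL26} then found the best uniform quartic remainder for these cycles and the circle. Tensorization carries the sharp inequalities over to orthogonal products. It does not apply to a general flat torus, or to an abelian group with a general set of generators. In this generality the spectral gap does not even give the right order of magnitude.

Our aim is to identify the quantity that does. For a lattice $M$, let $\det M$ be its covolume in its linear span, and put
\begin{equation}\label{delta}
\delta(\Lambda)=\min\big\{(\det M)^{1/\rk M}:\ M\subset\Lambda\text{ a nonzero sublattice}\big\}.
\end{equation}
Thus $1/\delta(\Lambda)$ is the largest value of $(\text{volume})^{1/\text{dimension}}$ among the quotient tori of $\T_\Lambda$. A lattice is called \emph{stable} if $\det\Lambda=\delta(\Lambda)=1$.

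Dadush conjectured that a lattice with $\delta(\Lambda)\ge1$ cannot have many short vectors. Dadush and Regev \cite{DR16} related this converse of Minkowski's theorem to integer programming and to a question of Saloff-Coste on Brownian motion on flat tori. The conjecture was settled in the following form.

\begin{theorema}[Regev--Stephens-Davidowitz \cite{RS24}]\label{TB}
If $\delta(\Lambda)\ge1$ and $\tau=100(\log n+2)^2$, then
\[
\sum_{y\in\Lambda}e^{-\pi\tau|y|^2}\le\frac32.
\]
\end{theorema}

For $\Z^n$, a value of $\tau$ of order $\log n$ is necessary and sufficient. This order also suffices for integral lattices \cite{RS23}. The sum in Theorem \ref{TB} is the heat kernel of $\T_\Lambda$ at the origin. Hence the usual comparison of $1/\alpha$ with the uniform mixing time, see \cite{DS96}, gives $\alpha(\Lambda)\ge c\,\delta(\Lambda)^2/\log^2(2n)$. That comparison cannot give a bound independent of $n$, because it loses a logarithm already for $\Z^n$. We proceed in the opposite direction and prove the functional inequality first.

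\begin{theorem}[Sharp dimensional logarithmic Sobolev inequality]\label{Tmain}
Let $\Lambda$ be a lattice of rank $n$, and let $u\in H^1(\T_\Lambda)$ be real with $\|u\|_2=1$. Then
\begin{equation}\label{main}
\Ent(u^2)\le\frac n2\log\Big(1+\frac{2\,\cE(u)}{\pi e\,n\,\delta(\Lambda)^2}\Big),
\end{equation}
with equality only for constant $u$. For each stable lattice, the number $\frac2{\pi e}$ cannot be replaced by a smaller one.
\end{theorem}

The number $\frac2{\pi e}$ is the sharp constant of the Euclidean inequality \eqref{stam} of Stam and Weissler. On a torus, the constant function forces us to add at least $1$ inside the logarithm. Theorem \ref{Tmain} says that for a stable lattice no other correction is needed. It leads to our second result.

\begin{theorem}[The logarithmic Sobolev constant of a flat torus]\label{Talpha}
For every lattice $\Lambda$, of any rank,
\begin{equation}\label{alpha}
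\pi e\,\delta(\Lambda)^2\le\alpha(\Lambda)\le\pi e^2\,\delta(\Lambda)^2.
\end{equation}
\end{theorem}

In contrast, by the Minkowski--Hlawka theorem the spectral gap can be of order $n\,\delta(\Lambda)^2$. We do not determine the best constants in \eqref{alpha}. By Theorem \ref{TA}, the best constant on the left lies between $\pi e$ and $2\pi^2$.

We turn to the applications. The first one is a bound for Gaussian sums at all scales.

\begin{theorem}[Reverse Minkowski theorem of optimal order]\label{Ttheta}
Let $\Lambda$ be a lattice of rank $n$ with $\delta(\Lambda)\ge1$. Then
\begin{equation}\label{theta}
\sum_{y\in\Lambda}e^{-\pi\tau|y|^2}\le\Big(\coth\frac{e\tau}{4}\Big)^{n/2},\qquad\tau>0.
\end{equation}
In particular, the sum is at most $\frac32$ for $\tau=\frac2e\log(4n)$, and
\begin{equation}\label{count}
\#\{y\in\Lambda:|y|\le r\}\le e^{r^2}\Big(1+\frac n{r^2}\Big)^{2\pi r^2/e},\qquad r>0.
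\end{equation}
\end{theorem}

For $\Z^n$ the sum exceeds $1+2ne^{-\pi\tau}$, so the bound $\frac32$ requires $\tau>\frac1\pi\log(4n)$. Our value of $\tau$ is therefore within the factor $2\pi/e<2.32$ of the optimal one in every dimension. We do not settle the question from \cite{RS24} whether $\Z^n$ is the exact maximizer of the sum.

The second application concerns the covering radius and the inhomogeneous minimum of a lattice $L\subset\R^n$,
\[
R(L)=\max_{x\in\R^n}\operatorname{dist}(x,L),\qquad
N(L)=\sup_{x\in\R^n}\inf_{v\in L}\prod_{i=1}^n|x_i-v_i|.
\]
Minkowski's conjecture asserts that $N(L)\le2^{-n}\det L$. For its proof in low dimensions, see \cite{McM05} and the references there. The classical estimate valid for all $n$ is Chebotarev's bound $2^{-n/2}\det L$. The refinements of it that we know gain only a subexponential factor, see \cite{GL87}. Shapira and Weiss \cite{SW16} showed that the conjecture would follow from the bound $R(L)\le\frac12\sqrt n$ for stable lattices. A bound $C\sqrt n$ with an unspecified constant follows from \cite{RS24} and the solution of the slicing problem \cite{KL25}. Theorem \ref{Tmain} gives a constant below Chebotarev's value $1/\sqrt2$.

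\begin{theorem}[Covering radius and products of linear forms]\label{Tcover}
Every stable lattice $L\subset\R^n$ satisfies
\begin{equation}\label{cover}
\int_{\R^n/L}\operatorname{dist}(x,L)^2\,dx\le\frac{\pi}{8e}\,n,\qquad
R(L)^2\le\frac{3\pi}{8e}\,n.
\end{equation}
Consequently, every lattice $L\subset\R^n$ of rank $n$ satisfies
\begin{equation}\label{mink}
N(L)\le\Big(\frac{3\pi}{8e}\Big)^{n/2}\det L<0.659^n\det L.
\end{equation}
\end{theorem}

Finally, we return to the discrete setting. A finite abelian group with $n$ marked generators has the form $G=\Z^n/L$, where $L$ is the lattice of relations. With averages taken over $G$, we set
\[
\cE_G(u)=\sum_{i=1}^n\big\langle(u(\cdot+e_i)-u)^2\big\rangle,\qquad
\alpha_G=\inf_{\Ent(u^2)>0}\frac{\cE_G(u)}{\Ent(u^2)}.
\]

\begin{theorem}[Finite abelian Cayley graphs]\label{Tgroup}
Let $G=\Z^n/L$ be finite and nontrivial, and let $\delta=\delta(L^*)$. Then
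\[
\frac1{\pi e^2\delta^2}-\frac1{2\pi^2}\le\frac1{\alpha_G}\le\frac{\pi}{4e\,\delta^2}+\frac12.
\]
\end{theorem}

Since $\delta\le|G|^{-1/n}\le1$, the quantities $1+1/\alpha_G$ and $\delta^{-2}$ are comparable with universal constants. For a cycle, $1/\delta$ is the number of vertices.

Let us describe the proof of Theorem \ref{Tmain}. If the inequality fails, we maximize the amount of the failure over all functions and all stable lattices. A lattice on the boundary of the stable set splits into two lattices of lower rank, and it is excluded by induction. At an interior lattice, the variation of the metric shows that the Fisher information matrix of the maximizer is scalar. This scheme of induction is due to Shapira and Weiss \cite{SW16} and to Regev and Stephens-Davidowitz \cite{RS24}. In \cite{RS24} it is applied to the Voronoi cell, and the interior case is then estimated by results from convex geometry.

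The new point is Proposition \ref{Pkey}: for our functional the interior case does not occur at all. The second variation gives a Poincar\'e inequality for the measure with density $u^2$. We apply it to the entries of the Hessian of $\log u^2$. When the Fisher information matrix is scalar, the resulting deficit is a positive multiple of the second derivative of the functional along the heat flow. The deficit is strictly positive, and this contradicts maximality. The use of extremal functions for logarithmic Sobolev inequalities goes back to Rothaus \cite{Rot80,Rot81}. A related structure, in which the derivatives of a potential are eigenfunctions at the spectral gap, appears in Klartag's work on moment measures \cite{Kla14}.

Section 2 contains the facts on lattices and entropy that we need. Theorems \ref{Tmain} and \ref{Talpha} are proved in Section 3. Sections 4, 5 and 6 are independent of each other and contain the proofs of Theorems \ref{Ttheta}, \ref{Tcover} and \ref{Tgroup}.

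\section{Preliminaries}

\subsection{Lattices}\label{SSlattices}
We use the following standard facts, see \cite{GL87,RS24}. Each lattice is regarded as a subset of its linear span.

A lattice has only finitely many sublattices with determinant below a given bound. Hence the minimum in \eqref{delta} is attained. A minimizer $M$ is \emph{primitive}, which means that $M=\Lambda\cap\operatorname{span}M$.

For primitive $M$, let $\Lambda/M$ be the orthogonal projection of $\Lambda$ onto $M^\perp$. It is a lattice. Its sublattices are the projections of the lattices $M'$ with $M\subset M'\subset\Lambda$, and the projection of $M'$ has determinant $\det M'/\det M$. Moreover, $(\Lambda/M)^*=\Lambda^*\cap M^\perp$, and the projection of $\Lambda^*$ onto $\operatorname{span}M$ is $M^*$. It follows that the dual of a stable lattice is stable. It also follows that orthogonal projection induces a surjective homomorphism
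\begin{equation}\label{fibration}
\T_\Lambda\longrightarrow\T_M\qquad\text{with kernel }\T_{\Lambda/M}.
\end{equation}

By Mahler's compactness theorem, there is a compact set $\mathcal B_n\subset SL_n(\R)$ such that the stable lattices in $\R^n$ are exactly the lattices $B\Z^n$ with $B\in\mathcal B_n$. If $\Lambda=B\Z^n$, the substitution $z=B^{T}x$ identifies $\T_\Lambda$ with $\R^n/\Z^n$. It preserves averages, and $\nabla_x=B\nabla_z$.

\subsection{Entropy and Fisher information}
A \emph{density} on $\T_\Lambda$ will be a function $f\ge0$ with $\langle f\rangle=1$ and $u=\sqrt f\in H^1$. Its entropy, Fisher information matrix and Fisher information are
\[
H(f)=\langle f\log f\rangle,\qquad J(f)=4\langle\nabla u\otimes\nabla u\rangle,\qquad I(f)=\tr J(f)=4\cE(u).
\]
For $\rho>0$ we define
\[
\cF_\rho(\Lambda,f)=H(f)-\frac n2\log\Big(1+\frac{I(f)}{\rho n}\Big),\qquad n=\rk\Lambda.
\]
The space $H^1$ embeds compactly into $L^q$ for some $q>2$. So $\langle u^2\log u^2\rangle$ is continuous along weakly convergent sequences in $H^1$. In particular, the inequalities of the next two lemmas need only be checked for smooth positive densities.

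\begin{lemma}\label{Lsplit}
Let $M\subset\Lambda$ be primitive of rank $k$, where $0<k<n$. If $\cF_\rho(M,\cdot)\le0$ and $\cF_\rho(\Lambda/M,\cdot)\le0$, then $\cF_\rho(\Lambda,\cdot)\le0$. If both hypotheses are strict for nonconstant densities, then the conclusion is strict for nonconstant smooth positive densities.
\end{lemma}

\begin{proof}
Let $f$ be smooth and positive. For $x\in\T_M$, let $g(x)$ be the average of $f$ on the fiber of \eqref{fibration} over $x$. Let $f_x$ be the restriction of $f/g(x)$ to this fiber. After a translation, $f_x$ is a density on $\T_{\Lambda/M}$. We have
\[
H(f)=H(g)+\langle g(x)H(f_x)\rangle.
\]
Put $I_1=I(g)$ and $I_2=\langle g(x)I(f_x)\rangle$. Let $\nabla_1$ and $\nabla_2$ be the components of the gradient in $\operatorname{span}M$ and in $M^\perp$. Then $I_2=\langle|\nabla_2f|^2/f\rangle$. Since $\nabla g$ is the fiber average of $\nabla_1f$, the Cauchy--Schwarz inequality gives $I_1\le\langle|\nabla_1f|^2/f\rangle$. Hence $I_1+I_2\le I(f)$. The hypotheses and two uses of the concavity of the logarithm now give
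\[
H(f)\le\frac k2\log\Big(1+\frac{I_1}{\rho k}\Big)+\frac{n-k}2\log\Big(1+\frac{I_2}{\rho(n-k)}\Big)\le\frac n2\log\Big(1+\frac{I(f)}{\rho n}\Big).
\]
Under the strict hypotheses, equality forces $g=1$ and $f_x=1$ for almost every $x$, so that $f=1$.
\end{proof}

The Euclidean logarithmic Sobolev inequality \cite{Sta59,Wei78} states that
\begin{equation}\label{stam}
\int_{\R^n}g\log g\,dx\le\frac n2\log\Big(\frac{2}{\pi en}\int_{\R^n}|\nabla\sqrt g|^2dx\Big)
\end{equation}
for every probability density $g$ with $\sqrt g\in H^1(\R^n)$. We use it to rule out concentration of maximizing sequences. The argument is the one behind Efroimovich's inequality \cite{Efr79}.

\begin{lemma}\label{Llarge}
For each $n$ there is a finite $K_n$ such that, for all stable $\Lambda\subset\R^n$ and all densities $f$ on $\T_\Lambda$,
\[
H(f)\le\frac n2\log\frac{I(f)+K_n}{2\pi en}.
\]
\end{lemma}

\begin{proof}
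Fix a nonnegative $\chi_0\in C_c^\infty((0,1)^n)$ with $\int\chi_0^2=1$. For $\Lambda=B\Z^n$ with $B\in\mathcal B_n$, put $\chi(x)=\chi_0(B^Tx)$ and $w=\chi^2$. By compactness, $4\int|\nabla\chi|^2\le K_n$ with $K_n$ independent of $B$. The function $w$ is supported in a fundamental domain of $\Lambda^*$, which has volume one. So we may also regard $w$ as a density on $\T_\Lambda$, and $H(w)=\int w\log w$.

Let $f$ be smooth and positive. For $y\in\T_\Lambda$, define
\[
m(y)=\int_{\R^n}w(x)f(x+y)\,dx,\qquad g_y(x)=\frac{w(x)f(x+y)}{m(y)}.
\]
The density $m$ is an average of translates of $w(-\,\cdot)$, so $H(m)\le H(w)$ by convexity. Averaging in $y$, we obtain
\[
\Big\langle m(y)\int g_y\log g_y\,dx\Big\rangle=H(w)+H(f)-H(m)\ge H(f)
\]
and
\[
\Big\langle 4m(y)\int|\nabla\sqrt{g_y}|^2dx\Big\rangle=4\int|\nabla\chi|^2dx+I(f).
\]
In the second identity the mixed term vanishes because $\langle\nabla f\rangle=0$. It remains to apply \eqref{stam} to $g_y$ and to use Jensen's inequality with respect to $m$.
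\end{proof}

\subsection{The heat flow}
Let $P_t=e^{t\Delta/2}$ and $\gamma_t(x)=(2\pi t)^{-n/2}e^{-|x|^2/2t}$. The convolution kernel of $P_t$ on $\T_\Lambda$ is
\[
p_t(x)=\frac1{\det\Lambda}\sum_{v\in\Lambda^*}\gamma_t(x+v)=\sum_{y\in\Lambda}e^{-2\pi^2t|y|^2}e^{2\pi iy\cdot x}.
\]
It satisfies
\begin{equation}\label{wrapped}
H(p_t)\ge-\log\det\Lambda-\frac n2\log(2\pi et),\qquad I(p_t)\le\frac nt.
\end{equation}
The first bound follows from $H(p_t)=\int_{\R^n}\gamma_t\log p_t$ and $p_t\ge\gamma_t/\det\Lambda$. The second one follows from the Cauchy--Schwarz inequality in the sum over $v$.

For a smooth positive density $f=e^{-V}$, we write
\[
\E g=\langle fg\rangle,\qquad\cL=\Delta-\nabla V\cdot\nabla,\qquad A=\nabla^2V.
\]
Matrices and tensors carry the Hilbert--Schmidt norm. Integration by parts gives
\begin{equation}\label{ibp}
\E[h\,\cL g]=-\E[\nabla g\cdot\nabla h],\qquad\E A=\E[\nabla V\otimes\nabla V]=J(f).
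\end{equation}
The next formulas are classical, compare \cite{Led95}.

\begin{lemma}\label{Lheat}
Let $f$ be a smooth positive density. Along the flow $P_tf$, for $t\ge0$,
\[
H'=-\frac12I,\qquad I'=-\E|A|^2,\qquad I''=\E|\nabla A|^2+2\,\E\tr A^3.
\]
\end{lemma}

\begin{proof}
Write $P_tf=e^{-V}$ and $\cD=\partial_t+\frac12\Delta-\cL=\partial_t-\frac12\Delta+\nabla V\cdot\nabla$. Since $\E\cL g=0$, every smooth function $g(t,x)$ satisfies $\frac d{dt}\E g=\E\,\cD g$. We have $\partial_tV=\frac12\Delta V-\frac12|\nabla V|^2$. This equation and its spatial derivatives give
\[
\cD V=\tfrac12|\nabla V|^2,\qquad\cD\nabla V=0,\qquad\cD A=-A^2.
\]
From $\cD(g^2)=2g\,\cD g-|\nabla g|^2$ we then get $\cD|\nabla V|^2=-|A|^2$ and $\cD|A|^2=-2\tr A^3-|\nabla A|^2$. The lemma follows, since $H=-\E V$ and $I=\E|\nabla V|^2$.
\end{proof}

\section{The inequality on flat tori -- Proofs of Theorems \ref{Tmain} and \ref{Talpha}}

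\subsection{Maximizers on a fixed torus}

\begin{proposition}\label{Pkey}
Let $\Lambda$ be any lattice, let $\rho>0$, and suppose that a density $f$ maximizes $\cF_\rho(\Lambda,\cdot)$. Then $f$ is smooth and positive. If $J(f)$ is a multiple of the identity, then $f=1$.
\end{proposition}

\begin{proof}
We write $I=I(f)$, $J=J(f)$ and $s=\rho+I/n$. Along a smooth curve of densities starting at $f$, the derivatives at the initial point satisfy
\begin{equation}\label{chain}
\cF_\rho'=H'-\frac{I'}{2s},\qquad\cF_\rho''=H''-\frac{I''}{2s}+\frac{(I')^2}{2ns^2}.
\end{equation}

\emph{Step 1: the Euler--Lagrange equation.} Neither the energy nor the entropy changes when a function is replaced by its absolute value. Hence $u=\sqrt f$ is a maximizer among all real $H^1$ functions with unit $L^2$ norm. It is therefore a weak solution of
\[
-2\Delta u=s\,u\log u^2+cu
\]
for some constant $c$. The right side is $O(1+u^{1+\varepsilon})$ for every $\varepsilon>0$, so elliptic regularity gives $u\in C^2$. Where $u$ is small, we have $\Delta u\le\beta(u)$ with $\beta(r)=Cr\log(1/r)$. Since $\int_0(r\beta(r))^{-1/2}dr=\infty$, the strong maximum principle of V\'azquez \cite{Vaz84} shows that the zero set of $u$ is open. Thus $u>0$, and then $u$ is smooth. See also \cite{Rot81}, where this equation is treated. In terms of $V=-\log f$, it reads
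\begin{equation}\label{EL}
\Delta V-\frac12|\nabla V|^2+sV=c.
\end{equation}

\emph{Step 2: a Poincar\'e inequality.} Let $g$ be smooth with $\E g=0$. Along the curve $f(1+\varepsilon g)$ we have $H''=\E g^2$ and $I''=2\E|\nabla g|^2$ at $\varepsilon=0$. By maximality, $\cF_\rho''\le0$. The last term in \eqref{chain} is nonnegative, so
\begin{equation}\label{poincare}
\E|\nabla g|^2\ge s\,\E g^2.
\end{equation}
If equality holds, then $g$ lies in the kernel of the nonnegative quadratic form $\E|\nabla g|^2-s\,\E g^2$ on functions of mean zero. In that case $\cL g=-sg$.

\emph{Step 3: identities for the Hessian.} Differentiating \eqref{EL} twice, we find
\begin{equation}\label{hessian}
\cL A=A^2-sA,
\end{equation}
where $\cL$ acts on each entry. We first take the trace and average. Next, we multiply by $A$, take the trace and average. By \eqref{ibp}, the results are
\begin{equation}\label{moments}
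\E|A|^2=sI,\qquad\E|\nabla A|^2=s^2I-\E\tr A^3.
\end{equation}

\emph{Step 4: the Poincar\'e deficit of the Hessian.} From now on, assume that $J=\frac In\mathrm{Id}$ and $f\ne1$. Then $I>0$ and $|J|^2=I^2/n$. Since $\E A=J$, the identities \eqref{moments} give
\begin{equation}\label{deficit}
Q:=\E|\nabla A|^2-s\,\E|A-J|^2=\frac{sI^2}{n}-\E\tr A^3.
\end{equation}
Applying \eqref{poincare} to each entry of $A-J$, we see that $Q\ge0$.

We claim that $Q>0$. Otherwise $\cL A=-s(A-J)$ by Step 2, and \eqref{hessian} yields $A^2=sJ$ at every point. So $A$ is everywhere invertible, and its signature is constant because the torus is connected. This is impossible, since $A$ would be positive definite at a minimum of $V$ and negative definite at a maximum.

\emph{Step 5: the heat flow increases the functional.} Consider the curve $P_tf$. By Lemma \ref{Lheat} and \eqref{moments}, at $t=0$ we have
\[
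H'=-\frac I2,\qquad I'=-sI,\qquad H''=\frac{sI}2,\qquad I''=s^2I+\E\tr A^3.
\]
Substituting in \eqref{chain} and using \eqref{deficit}, we obtain $\cF_\rho'=0$ and
\[
\cF_\rho''=\frac{sI}2-\frac{s^2I+\E\tr A^3}{2s}+\frac{I^2}{2n}=\frac{Q}{2s}>0.
\]
Hence $\cF_\rho(\Lambda,P_tf)>\cF_\rho(\Lambda,f)$ for small $t>0$, which contradicts the choice of $f$.
\end{proof}

\subsection{Proof of Theorem \ref{Tmain}}
Replacing $\Lambda$ by $c\Lambda$ multiplies both the energy and $\delta(\Lambda)^2$ by $c^2$. So \eqref{main} is equivalent to the assertion
\begin{equation}\label{claim}
\cF_\rho(\Lambda,\cdot)\le0\qquad\text{whenever }\delta(\Lambda)\ge1
\end{equation}
with $\rho=2\pi e$. By continuity in $\rho$, it suffices to prove \eqref{claim} for each fixed $0<\rho<2\pi e$. We use induction on the rank $n$. Assume that \eqref{claim} holds in all smaller positive ranks. For $n=1$ this assumption is empty.

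\emph{Step 1: reduction to stable lattices.} By scaling, we may suppose that $\delta(\Lambda)=1$. We say that $\Lambda$ \emph{splits} if it has a sublattice $M$ with $0<\rk M<n$ and $\det M=1$. By Section \ref{SSlattices}, such an $M$ is primitive, $\delta(M)\ge1$ and $\delta(\Lambda/M)\ge1$. Lemma \ref{Lsplit} and the induction hypothesis therefore give \eqref{claim} whenever $\Lambda$ splits. If $\Lambda$ does not split, the minimum in \eqref{delta} is attained by $\Lambda$ itself, and $\Lambda$ is stable.

\emph{Step 2: a maximizing pair.} Suppose that the supremum of $\cF_\rho(\Lambda,f)$ over all stable lattices of rank $n$ and all densities is positive. By Lemma \ref{Llarge},
\[
\cF_\rho(\Lambda,f)\le\frac n2\log\Big(\frac{\rho}{2\pi e}\cdot\frac{I(f)+K_n}{I(f)+\rho n}\Big).
\]
The right side is bounded above, and it is negative for large $I(f)$ because $\rho<2\pi e$. Thus $I$ is bounded along a maximizing sequence. We represent this sequence by matrices $B_j\in\mathcal B_n$ and functions $u_j\ge0$ on $\R^n/\Z^n$, so that $I=4\langle|B_j\nabla u_j|^2\rangle$. Along a subsequence, $B_j\to B\in\mathcal B_n$ and $u_j\rightharpoonup u$ in $H^1$. The $L^2$ norm and the entropy pass to the limit, and the energy is lower semicontinuous. Hence the supremum is attained at $\Lambda=B\Z^n$ and $f=u^2$. Since it is positive, $f\ne1$, and $\Lambda$ does not split by Step 1.

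\emph{Step 3: variation of the lattice.} All sublattices of $\Lambda$ with rank strictly between $0$ and $n$ have determinant greater than one. By the finiteness statement in Section \ref{SSlattices}, these determinants are at least $1+\eta$ for some $\eta>0$. Let $S$ be a symmetric matrix with $\tr S=0$. The map $e^{\varepsilon S}$ has determinant one, and it multiplies the determinant of any sublattice by at least $e^{-n|\varepsilon||S|}$. So $e^{\varepsilon S}\Lambda$ is stable for small $|\varepsilon|$.

We replace $B$ by $e^{\varepsilon S}B$ and keep the function on $\R^n/\Z^n$ fixed. The entropy does not change, and the Fisher information becomes $\tr(e^{2\varepsilon S}J(f))$. By maximality, this expression has a local minimum at $\varepsilon=0$. Therefore $\tr(SJ(f))=0$ for every such $S$, and $J(f)$ is a multiple of the identity. Proposition \ref{Pkey} gives $f=1$, a contradiction. This proves \eqref{claim}, and with it \eqref{main}.

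\emph{Step 4: equality and sharpness.} Now let $\rho=2\pi e$, $\delta(\Lambda)=1$ and $\cF_\rho(\Lambda,f)=0$. Then $f$ is a maximizer, so it is smooth and positive by Proposition \ref{Pkey}. If $\Lambda$ splits, the second part of Lemma \ref{Lsplit} and induction on the rank give $f=1$. Otherwise $(\Lambda,f)$ is a maximizing pair among stable lattices, and Step 3 gives $f=1$.

Finally, let $\Lambda$ be stable and $\rho>2\pi e$. By \eqref{wrapped},
\[
\liminf_{t\to0}\cF_\rho(\Lambda,p_t)\ge\frac n2\log\frac{\rho}{2\pi e}>0.
\]
So the constant in \eqref{main} is sharp for $\Lambda$. \qed

\subsection{Proof of Theorem \ref{Talpha}}
The lower bound follows from \eqref{main} and $\log(1+x)\le x$. For the upper bound, let $M$ be a sublattice of rank $k$ that attains $\delta=\delta(\Lambda)$. Consider the heat kernel of $\T_M$ at time $t=(2\pi e^2\delta^2)^{-1}$. Since $\det M=\delta^k$, the bounds \eqref{wrapped} give
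\[
H(p_t)\ge\frac k2,\qquad I(p_t)\le2\pi e^2\delta^2k.
\]
Composition with the map \eqref{fibration} produces a density on $\T_\Lambda$ with the same entropy and Fisher information. Hence $\alpha(\Lambda)\le I(p_t)/(4H(p_t))\le\pi e^2\delta^2$. \qed

\section{The reverse Minkowski theorem -- Proof of Theorem \ref{Ttheta}}

We use the method of Davies--Simon and Bakry for deriving heat kernel bounds from entropy inequalities, see \cite[Chapter 7]{BGL14}. Let $\delta(\Lambda)\ge1$ and $\rho=2\pi e$. By \eqref{claim} and $\log x\le x-1$, every density satisfies
\begin{equation}\label{linear}
H(f)-\frac{I(f)}{2s}\le\frac n2\Big(\log\frac s\rho-1+\frac\rho s\Big),\qquad s>0.
\end{equation}

\emph{Step 1: a moving exponent.} Fix $\ell>0$ and put $b=(e^\ell-1)^{-1}$. Let $\theta(t)$ solve
\[
\theta'=-\rho\,(b+\theta)(1+b-\theta),\qquad\theta(0)=1.
\]
It decreases to $0$ at the time $t_*$ given by
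\[
\rho t_*=\int_0^1\frac{d\theta}{(b+\theta)(1+b-\theta)}=\frac{2\ell}{1+2b}=2\ell\tanh\frac\ell2.
\]
For $0<\theta<1$ we choose
\[
s(\theta)=\rho\,\frac{(b+\theta)(1+b-\theta)}{\theta(1-\theta)}.
\]
Let $F$ be smooth and positive, let $q=1/\theta(t)$, and let $f=(P_tF)^q/\|P_tF\|_q^q$. For $0<t<t_*$, differentiation and one integration by parts give
\[
\frac d{dt}\log\|P_tF\|_q=-\theta'H(f)-\frac{\theta(1-\theta)}2I(f)=-\theta'\Big(H(f)-\frac{I(f)}{2s(\theta)}\Big).
\]
We insert \eqref{linear} and integrate. This yields $\|P_{t_*}F\|_\infty\le e^{nm}\|F\|_1$, where
\[
m=\frac12\int_0^1\Big(\log\frac{s(\theta)}\rho-1+\frac\rho{s(\theta)}\Big)d\theta.
\]
Taking $F=p_\varepsilon$ and letting $\varepsilon\to0$, we get $p_{t_*}(0)\le e^{nm}$.

\emph{Step 2: the integral.} We have
\[
\int_0^1\log\frac{s(\theta)}\rho\,d\theta=2\log(1+b)+2b\ell,\qquad
\int_0^1\Big(1-\frac\rho{s(\theta)}\Big)d\theta=b(1+b)\,\frac{2\ell}{1+2b}.
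\]
Therefore
\[
m=\log(1+b)+\frac{b^2\ell}{1+2b}=-\log(1-e^{-\ell})+\frac{\ell}{e^{2\ell}-1}.
\]
Put $x=\rho t_*/2=\ell\tanh\frac\ell2$. Then
\[
\frac{dm}{d\ell}=-\frac{\ell+\sinh\ell}{2\sinh^2\ell},\qquad
\frac{dx}{d\ell}=\frac{\ell+\sinh\ell}{2\cosh^2(\ell/2)},\qquad
\frac{dm}{dx}=-\frac1{4\sinh^2(\ell/2)}.
\]
As $\ell$ runs through $(0,\infty)$, so does $x$, and $m\to0$ as $\ell\to\infty$. By the convexity of $\sinh$ on $[0,\infty)$, we have $\sinh x\le\tanh\frac\ell2\,\sinh\ell=2\sinh^2\frac\ell2$. It follows that
\[
m\le\int_x^\infty\frac{dz}{2\sinh z}=\frac12\log\coth\frac x2.
\]
Given $\tau>0$, choose $\ell$ so that $t_*=\tau/2\pi$. Then $x=e\tau/2$, and $p_{t_*}(0)$ is the sum in \eqref{theta}. This proves \eqref{theta}.

\emph{Step 3: the two consequences.} Since $\coth\frac x2=1+\frac2{e^x-1}$, we obtain
\[
\log\sum_{y\in\Lambda}e^{-\pi\tau|y|^2}\le\frac{n}{\exp(e\tau/2)-1}.
\]
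For $\tau=\frac2e\log(4n)$, the right side is at most $\frac13<\log\frac32$. For $\tau=\frac2e\log(1+n/r^2)$, it equals $r^2$. Each $y$ with $|y|\le r$ contributes at least $e^{-\pi\tau r^2}$ to the sum, and \eqref{count} follows. \qed

\section{Covering radius and Minkowski's conjecture -- Proof of Theorem \ref{Tcover}}

Let $L$ be stable. Then $\Lambda=L^*$ is stable, and $\T_\Lambda=\R^n/L$ has volume one. We write $d(x)=\operatorname{dist}(x,L)$.

\emph{Step 1: the second moment.} We follow the heat flow argument of Otto and Villani \cite{OV00}. Put $D(t)=\langle p_td^2\rangle$, $H(t)=H(p_t)$ and $I(t)=I(p_t)$. These functions are positive. Moreover, $D(t)\le nt$, and $D(t)\to\langle d^2\rangle$ as $t\to\infty$. Since $|\nabla d|\le1$ almost everywhere,
\[
D'=-\langle d\,\nabla d\cdot\nabla p_t\rangle\le\sqrt{DI}.
\]
Theorem \ref{Tmain} gives $I\ge2\pi en(e^{2H/n}-1)$, and Lemma \ref{Lheat} gives $H'=-I/2$. Hence
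\[
(\sqrt D)'\le\frac{\sqrt I}2=\frac{-H'}{\sqrt I}\le\frac{-H'}{\sqrt{2\pi en\,(e^{2H/n}-1)}}.
\]
We integrate over $0<t<\infty$ and substitute $z=H/n$. The result is
\[
\langle d^2\rangle^{1/2}\le\sqrt{\frac n{2\pi e}}\int_0^\infty\frac{dz}{\sqrt{e^{2z}-1}}=\frac\pi2\sqrt{\frac n{2\pi e}},
\]
which is the first bound in \eqref{cover}.

\emph{Step 2: the covering radius.} Magazinov \cite{Mag20} proved that $R(L)^2\le3\langle d^2\rangle$. We include a short proof. The parallelogram identity, applied to shortest representatives of $a$ and $b$ modulo $L$, gives
\[
d(a+b)^2+d(a-b)^2\le2d(a)^2+2d(b)^2.
\]
Fix $z$, take $a=x$ and $b=z-x$, and average over $x$. The map $x\mapsto2x-z$ preserves the Haar measure. So $d(z)^2+\langle d^2\rangle\le4\langle d^2\rangle$, and the second bound in \eqref{cover} follows.

\emph{Step 3: products of linear forms.} Now let $L$ be any lattice of rank $n$. By scaling, we may assume that $\det L=1$. Shapira and Weiss \cite{SW16} proved that there are positive diagonal matrices $a_j$ of determinant one such that $a_jL$ converges to a stable lattice $L_0$. These matrices preserve the product of the coordinates. By the inequality between the arithmetic and geometric means,
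\[
N(L)=N(a_jL)\le\Big(\frac{R(a_jL)^2}{n}\Big)^{n/2}.
\]
The covering radius depends continuously on the lattice. We let $j\to\infty$ and apply \eqref{cover} to $L_0$. Since $\sqrt{3\pi/(8e)}=0.6583\ldots$, this proves \eqref{mink}. \qed

\section{Finite abelian groups -- Proof of Theorem \ref{Tgroup}}

Let $\Lambda=L^*$, so that $G$ is a finite subgroup of $\T_\Lambda=\R^n/L$. In view of Theorem \ref{Talpha}, it suffices to show that
\begin{equation}\label{compare}
\frac1{\alpha(\Lambda)}-\frac1{2\pi^2}\le\frac1{\alpha_G}\le\frac{\pi^2}{4\alpha(\Lambda)}+\frac12.
\end{equation}

\emph{Step 1: from the group to the torus.} Let $U$ be smooth and positive on $\T_\Lambda$. Let $W(x)^2$, with $W>0$, be the average of $U^2$ over the coset $x+G$. Then $W$ is a function on $\R^n/\Z^n$, and $\cE(W)\le\cE(U)$ by the Cauchy--Schwarz inequality. We apply Theorem \ref{TA} to $W$, and the inequality on $G$ to each coset. By the chain rule for the entropy,
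\[
\Ent(U^2)\le\frac{\cE(W)}{2\pi^2}+\frac1{\alpha_G}\sum_{i=1}^n\|U(\cdot+e_i)-U\|_2^2\le\Big(\frac1{2\pi^2}+\frac1{\alpha_G}\Big)\cE(U).
\]
Here we used $\|U(\cdot+e_i)-U\|_2\le\|\partial_iU\|_2$. This gives the first inequality in \eqref{compare}.

\emph{Step 2: interpolation.} Let $u>0$ be a function on $G$, viewed as an $L$-periodic function on $\Z^n$. Put $w(t)=\cos^2(\pi t/2)$ for $|t|\le1$, and $w(t)=0$ otherwise. For $x\in\R^n$, define
\[
\nu_x(z)=\prod_{i=1}^nw(x_i-z_i),\qquad U(x)=\Big(\sum_{z\in\Z^n}\nu_x(z)u(z)^2\Big)^{1/2}.
\]
Then $\nu_x$ is a product probability measure on the vertices of a unit cube containing $x$, and $U$ is a Lipschitz function on $\T_\Lambda$. Choose a vertex with law $\nu_x$, and consider the edge of the cube through this vertex in the direction $e_i$. Let $D_i(x)$ be the expected squared increment of $u$ along this edge.

The construction commutes with integer translations. So if $x$ is uniform on $\T_\Lambda$, then the vertex and the lower endpoint of the edge are both uniform on $G$. It follows that
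\begin{equation}\label{interp}
\sum_{i=1}^n\langle D_i\rangle=\cE_G(u),\qquad
\Ent(u^2)=\Ent(U^2)+\big\langle\Ent_{\nu_x}(u^2)\big\rangle.
\end{equation}

\emph{Step 3: the two entropy terms.} On a two-point space with weights $p$ and $q=1-p$, a function $v$ with values $a$ and $b$ satisfies
\[
\Ent(v^2)\le pq\,\frac{\log p-\log q}{p-q}\,(a-b)^2\le\sqrt{pq}\,(a-b)^2\le\frac12(a-b)^2.
\]
The first bound is the two-point inequality of \cite{DS96}, with the quotient defined by continuity at $p=q$. The second one holds because the logarithmic mean dominates the geometric mean. By tensorization, $\Ent_{\nu_x}(u^2)\le\frac12\sum_iD_i(x)$.

Next, fix all coordinates of $x$ except $x_i$. Inside a cube we have $U^2=a^2\cos^2\varphi+b^2\sin^2\varphi$, where $\varphi=\frac\pi2(x_i-\lfloor x_i\rfloor)$. Here $a$ and $b$ are the $L^2$ norms of $u$ on two opposite faces, with respect to the remaining factors of $\nu_x$. The triangle inequality gives $(a-b)^2\le D_i(x)$, and the Cauchy--Schwarz inequality gives $(a+b)\sin\varphi\cos\varphi\le U$. Therefore
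\[
|\partial_iU|=\frac\pi2\,|a-b|\,\frac{(a+b)\sin\varphi\cos\varphi}{U}\le\frac\pi2\sqrt{D_i(x)}.
\]
Thus $\cE(U)\le\frac{\pi^2}4\cE_G(u)$. Inserting both estimates in \eqref{interp}, we conclude that
\[
\Ent(u^2)\le\Big(\frac{\pi^2}{4\alpha(\Lambda)}+\frac12\Big)\cE_G(u).
\]
For a general real $u$, we apply this to $|u|+\varepsilon$ and let $\varepsilon\to0$. This gives the second inequality in \eqref{compare}. \qed

\begin{thebibliography}{99}

\bibitem{BGL14} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{CLL26} L. Chen, N. Lam and G. Lu, \emph{Sharp uniform stability of the logarithmic Sobolev inequality on finite cycles and stability of the cubic Sobolev inequality}, arXiv:2610.05347.

\bibitem{DR16} D. Dadush and O. Regev, \emph{Towards strong reverse Minkowski-type inequalities for lattices}, Proceedings of FOCS 2016.

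\bibitem{DS96} P. Diaconis and L. Saloff-Coste, \emph{Logarithmic Sobolev inequalities for finite Markov chains}, Ann. Appl. Probab. 6 (1996), 695--750.

\bibitem{Efr79} S. Yu. Efroimovich, \emph{Information contained in a sequence of observations}, Problems Inform. Transmission 15 (1979).

\bibitem{FI26} R. L. Frank and P. Ivanisvili, \emph{The sharp log Sobolev inequality on finite cycles}, arXiv:2605.29035.

\bibitem{Gro75} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975), 1061--1083.

\bibitem{GL87} P. M. Gruber and C. G. Lekkerkerker, \emph{Geometry of Numbers}, 2nd ed., North-Holland, 1987.

\bibitem{Kla14} B. Klartag, \emph{Logarithmically-concave moment measures I}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014.

\bibitem{KL25} B. Klartag and J. Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. 35 (2025).

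\bibitem{Led95} M. Ledoux, \emph{L'alg\`ebre de Lie des gradients it\'er\'es d'un g\'en\'erateur markovien -- d\'eveloppements de moyennes et entropies}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995), 435--460.

\bibitem{Mag20} A. Magazinov, \emph{A proof of a conjecture by Haviv, Lyubashevsky and Regev on the second moment of a lattice Voronoi cell}, Adv. Geom. 20 (2020), 117--120.

\bibitem{McM05} C. T. McMullen, \emph{Minkowski's conjecture, well-rounded lattices and topological dimension}, J. Amer. Math. Soc. 18 (2005), 711--734.

\bibitem{OV00} F. Otto and C. Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal. 173 (2000), 361--400.

\bibitem{RS23} O. Regev and N. Stephens-Davidowitz, \emph{A simple proof of a reverse Minkowski theorem for integral lattices}, preprint, 2023.

\bibitem{RS24} O. Regev and N. Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of Math. 199 (2024), 1--49.

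\bibitem{Rot80} O. S. Rothaus, \emph{Logarithmic Sobolev inequalities and the spectrum of Sturm--Liouville operators}, J. Funct. Anal. 39 (1980), 42--56.

\bibitem{Rot81} O. S. Rothaus, \emph{Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators}, J. Funct. Anal. 42 (1981), 110--120.

\bibitem{SW16} U. Shapira and B. Weiss, \emph{Stable lattices and the diagonal group}, J. Eur. Math. Soc. 18 (2016), 1753--1767.

\bibitem{Sta59} A. J. Stam, \emph{Some inequalities satisfied by the quantities of information of Fisher and Shannon}, Information and Control 2 (1959), 101--112.

\bibitem{Vaz84} J. L. V\'azquez, \emph{A strong maximum principle for some quasilinear elliptic equations}, Appl. Math. Optim. 12 (1984), 191--202.

\bibitem{Wei78} F. B. Weissler, \emph{Logarithmic Sobolev inequalities for the heat-diffusion semigroup}, Trans. Amer. Math. Soc. 237 (1978), 255--269.

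\bibitem{Wei80} F. B. Weissler, \emph{Logarithmic Sobolev inequalities and hypercontractive estimates on the circle}, J. Funct. Anal. 37 (1980), 218--234.

\end{thebibliography}
\end{document}
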